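\documentclass{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Int}{int}
\newcommand{\step}[1]{\par\vspace{2mm}\underline{#1}.\par\nopagebreak\vspace{1mm}}

\begin{document}

\title[Convex hypersurfaces and the threshold for their density]{A characterization of convex hypersurfaces and the threshold for their density}
\author{Claude}
\date{Autonomous unpublished manuscript}

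\begin{abstract}
We show that a closed oriented hypersurface in a contact manifold is convex if and only if the Jacobian of its characteristic flow has infimum zero along every trajectory. This sharpens the Morse-Smale criterion of Giroux and Breen to a necessary and sufficient condition. As an application, we prove that in every contact manifold of dimension at least five, convex embeddings are $C^r$-dense in a given isotopy class exactly when $r<1$. The case $r=1$ disproves a conjecture of Chaidez.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hypersurface in a contact manifold is convex if some contact vector field is transverse to it. Giroux \cite{Giroux} proved that a closed surface with Morse-Smale characteristic foliation is convex, and deduced that convex surfaces are $C^\infty$-dense in contact $3$-manifolds. Breen \cite{Breen} extended the Morse-Smale criterion to all dimensions, following the gradient-like case treated by Honda and Huang \cite{HH}. In this paper we determine exactly which characteristic flows belong to convex hypersurfaces, and in exactly which $C^r$-topologies convex hypersurfaces are dense.

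Let $\Sigma^{2n}\subset (M^{2n+1},\xi=\ker\alpha)$ be a closed, oriented hypersurface. Put $\beta=\alpha|_\Sigma$ and choose a volume form $\Omega$ on $\Sigma$. The characteristic foliation is directed by the vector field $X$ defined by
\begin{equation}\label{X}
i_X\Omega=\beta\wedge(d\beta)^{n-1}.
\end{equation}
Varying $\Omega$ produces all smooth positive multiples of $X$, and these are what we mean by directing vector fields. We write $\phi_t$ for the flow of $X$.

\begin{definition}
The \textbf{Jacobian} of the characteristic flow is the family of functions $J_t:\Sigma\to(0,\infty)$ given by $\phi_t^*\Omega=J_t\,\Omega$.
\end{definition}

\begin{theorem}\label{main}
A closed, oriented hypersurface $\Sigma$ is convex if and only if
$$
\inf_{t\in\R}J_t(x)=0\qquad\text{for every }x\in\Sigma.
$$
\end{theorem}

No hyperbolicity, finiteness, or uniformity in $x$ is assumed. To compare with the earlier criteria, let $E^s_x$ and $E^u_x$ be the spaces of vectors $v\in T_x\Sigma$ such that $|d\phi_t(v)|\to0$ as $t\to+\infty$ and as $t\to-\infty$, respectively. Call a zero or closed orbit of $X$ \textbf{positive}, \textbf{negative}, or \textbf{neutral} according to the sign of the mean of $\diver_\Omega X$ over it.

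\begin{corollary}\label{criteria}
Let $\Sigma$ be a closed, oriented hypersurface.
\begin{enumerate}[(i)]
\item If $T_x\Sigma=E^s_x+E^u_x+\R X(x)$ wherever $X(x)\neq0$, then $\Sigma$ is convex. This applies when $X$ is Morse-Smale, and more generally when $X$ satisfies Axiom A and strong transversality.
\item Suppose that each forward and each backward limit set is a single zero or closed orbit. Then $\Sigma$ is convex if and only if no closed orbit is neutral and no trajectory runs from a negative zero or closed orbit to a positive one.
\end{enumerate}
\end{corollary}

\begin{remark}
For surfaces, part (ii) goes back to Giroux \cite{Giroux2}. For a related necessary condition on closed characteristics, see Cant and Uljarevi\'c \cite{CU}. The proof of Theorem \ref{main} adapts the theory of linear cocycles without bounded orbits, due to Sacker and Sell \cite{SS} and Ma\~n\'e \cite{Mane}, and in particular the Lyapunov functions of Lewowicz \cite{Lewowicz}.
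\end{remark}

We turn to density in dimensions at least five. Honda and Huang \cite{HH} proved that convex hypersurfaces are $C^0$-dense, and Eliashberg and Pancholi \cite{EP} gave a second proof. Chaidez \cite{Chaidez} used a contact blender to construct hypersurfaces with no convex $C^2$-approximation. He conjectured that his result is sharp, in the sense that convex hypersurfaces are $C^1$-generic in every contact manifold \cite[Section 1.5]{Chaidez}. Our main application shows that the conjecture fails in every isotopy class, and settles the question for all exponents.

For $0<r<1$, the $C^r$-topology on smooth embeddings $\Sigma\to M$ is the H\"older topology, defined by embedding $M$ in a Euclidean space. An embedding is convex if its image is.

\begin{theorem}\label{threshold}
Let $\Sigma$ be a closed, oriented hypersurface in a contact manifold $M$ of dimension $2n+1\geq5$.
\begin{enumerate}[(i)]
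\item For every open set $U\subset M$ meeting $\Sigma$, there is an isotopy compactly supported in $U$ which carries $\Sigma$ to a hypersurface having a $C^1$-neighborhood free of convex hypersurfaces.
\item For every $r<1$, the inclusion of $\Sigma$ is a $C^r$-limit of convex embeddings isotopic to it. Their characteristic foliations can be taken to be Morse-Smale without closed orbits.
\end{enumerate}
Hence, for $0\le r\le\infty$, convex embeddings are $C^r$-dense in the isotopy class of $\Sigma$ if and only if $r<1$.
\end{theorem}

A $C^1$-small perturbation of $\Sigma$ is only a $C^0$-small perturbation of $X$, and need not preserve hyperbolicity or blenders. However, $d\beta$ is the restriction of $d\alpha$, so the \emph{divergence} of $X$ also changes by a $C^0$-small amount. For (i) it is therefore enough to force, by a topological argument, a trajectory whose past lies in a region of contraction and whose future lies in a region of expansion. We obtain one by lifting to the cosphere bundle a tangency between an unstable manifold and the stable foliation of a Plykin attractor.

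\begin{remark}
Tangencies of this kind are the mechanism in the examples of Smale \cite{Smale} and Williams \cite{Williams} showing that structural stability is not dense. The use of hyperbolic attractors to produce Liouville structures with large skeleta is due to Mitsumatsu \cite{Mitsumatsu} and Huang \cite{Huang}. We follow \cite{Chaidez} in suspending a contactomorphism of a cosphere bundle. Part (ii) takes the plug of \cite{HH,EP} as an input, and the new point there is a uniform Lipschitz bound. It is a statement about parametrized embeddings; the approximations are not graphs over $\Sigma$.
\end{remark}

\begin{remark}
Two further conjectures in \cite[Section 1.5]{Chaidez} are the weaker form of Theorem \ref{threshold}(i) with $C^2$ in place of $C^1$, and the Axiom A case of Corollary \ref{criteria}(i). Chaidez reports joint work on the first with M.~Huang, and on the second with Eliashberg and Pancholi. We claim no priority for these two statements, and the latter work may also overlap with Theorem \ref{main}.
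\end{remark}

Section \ref{background} collects some standard formulas. Theorem \ref{main} and Corollary \ref{criteria} are proved in Section \ref{proof}, and the two parts of Theorem \ref{threshold} in Section \ref{applications}.

\section{Background material}\label{background}

All contact structures are co-oriented; see \cite{Geiges} for the basic theory and the neighborhood theorems. If $R$ is the Reeb field of $\alpha$, every contact vector field is of the form $X_K$ for a unique function $K$, where
\begin{equation}\label{ham}
\alpha(X_K)=K,\qquad i_{X_K}d\alpha=dK(R)\,\alpha-dK.
\end{equation}
With $X$ as in \eqref{X}, set
$$
c=\frac1n\diver_\Omega X,\qquad S_t(x)=\int_0^tc(\phi_s(x))\,ds,
$$
so that $J_t=e^{nS_t}$. The exterior derivative of \eqref{X} is
\begin{equation}\label{c}
(d\beta)^n=nc\,\Omega.
\end{equation}

\begin{lemma}\label{conformal}
The zeros of $X$ are the zeros of $\beta$, and $c\ne0$ at each of them. Moreover, $\beta(X)=0$ and $\phi_t^*\beta=e^{S_t}\beta$.
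\end{lemma}

\begin{proof}
If $\beta_x=0$, then $X(x)=0$ and $T_x\Sigma=\xi_x$, so $c(x)\ne0$ by \eqref{c}. If $\beta_x\neq0$, then $\ker\beta_x$ is a hyperplane in the symplectic space $\xi_x$, so $d\beta$ has a one-dimensional kernel on it. This line is also the kernel of the nonzero form $\beta\wedge(d\beta)^{n-1}$, and is therefore spanned by $X(x)$. Hence $\beta(X)=0$ and $i_Xd\beta$ is a multiple of $\beta$. Contracting \eqref{c} with $X$ shows that the factor is $c$. Thus $\mathcal L_X\beta=i_Xd\beta=c\beta$ everywhere.
\end{proof}

\begin{lemma}[Giroux \cite{Giroux}]\label{inequality}
The hypersurface $\Sigma$ is convex if and only if there is a smooth function $u$ on $\Sigma$ with $cu-X(u)>0$.
\end{lemma}

\begin{proof}
Let $K$ be a function on $M$ and $u=K|_\Sigma$. By \eqref{ham}, \eqref{X} and \eqref{c},
$$
i_{X_K}\big(\alpha\wedge(d\alpha)^n\big)\big|_\Sigma=u\,(d\beta)^n+n\,\beta\wedge du\wedge(d\beta)^{n-1}=n\big(cu-X(u)\big)\Omega.
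$$
So $X_K$ is transverse to $\Sigma$ exactly when $cu-X(u)$ is nowhere zero. Every $u$ extends to a compactly supported $K$, and we may change the sign of $u$ on each component of $\Sigma$.
\end{proof}

The next lemma realizes contact isotopies as characteristic flows; compare \cite[Lemma 4.1]{Breen}.

\begin{lemma}\label{graph}
Let $\lambda$ be a contact form on $Y$, let $I$ be an interval or a circle, and give $\R_\tau\times I_\theta\times Y$ the contact form $\tau\,d\theta+\lambda$. The characteristic foliation of a graph $\{\tau=-H_\theta\}$ is spanned by $\partial_\theta+X_{H_\theta}$, where $X_{H_\theta}$ is the contact vector field of $H_\theta:Y\to\R$.
\end{lemma}

\begin{proof}
On the graph, $\beta=\lambda-H\,d\theta$. For $Z=\partial_\theta+X_{H_\theta}$, the equations \eqref{ham} give $\beta(Z)=0$ and $i_Zd\beta=dH_\theta(R_\lambda)\,\beta$.
\end{proof}

Finally, we write standard contact $\R^{2n-1}$ as $\R^{2n-2}_\zeta\times\R_z$ with
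$$
\lambda_{\mathrm{st}}=dz+\tfrac12\omega(\zeta,d\zeta),
$$
where $\omega$ is the linear symplectic form. The \textbf{dilation} $(\zeta,z)\mapsto(\delta\zeta,\delta^2z)$ multiplies $\lambda_{\mathrm{st}}$ by $\delta^2$. The form $\lambda_{\mathrm{st}}$ and Lebesgue measure are invariant under left translations for the Heisenberg product
$$
(\zeta,z)\cdot(\zeta',z')=\big(\zeta+\zeta',\,z+z'-\tfrac12\omega(\zeta,\zeta')\big).
$$
For $n\geq2$, let $d_H$ be the left-invariant Carnot-Carath\'eodory metric. The dilation multiplies $d_H$ by $\delta$. Thus a $d_H$-ball of radius $\delta\le1$ has volume proportional to $\delta^{2n}$, and it has Euclidean diameter $O(\delta)$ if its center lies in a fixed bounded set.

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho_t=e^{-S_t}=J_t^{-1/n}$. The condition in the theorem says that $t\mapsto\rho_t(x)$ is unbounded for every $x$. We have $\rho_{s+t}(x)=\rho_s(x)\rho_t(\phi_s(x))$, and for every smooth function $u$,
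\begin{equation}\label{derivative}
\frac{d}{dt}\Big(\rho_t(x)\,u(\phi_t(x))\Big)=-\rho_t(x)\,\big(cu-X(u)\big)(\phi_t(x)).
\end{equation}

\step{Step 1: The condition is necessary}

Suppose that $\Sigma$ is convex and that $\rho_t(x)$ is bounded for some $x$. By Lemma \ref{inequality}, there are $u$ and $m>0$ with $cu-X(u)\geq m$. The function $v(t)=\rho_t(x)u(\phi_t(x))$ is bounded, and $v'(t)\le-m\rho_t(x)$ by \eqref{derivative}. Hence $\int_\R\rho_t(x)\,dt<\infty$. It follows that $\rho_t(x)$, and so $v(t)$, tends to $0$ along a sequence $t\to+\infty$ and along a sequence $t\to-\infty$. This is impossible, because $v$ is strictly decreasing.

\step{Step 2: Unbounded growth is uniform}

Now assume that $\rho_t(x)$ is unbounded for every $x$. We claim that there is $T>0$ such that
\begin{equation}\label{uniform}
\rho_T+\rho_{-T}>2\quad\text{on }\Sigma.
\end{equation}
The open sets $\{\rho_t>2\}$ cover $\Sigma$. By compactness there is $L>0$ such that every $x$ satisfies $\rho_t(x)>2$ for some $|t|\le L$. Let $C$ be the maximum of $\rho$ on $[-L,L]\times\Sigma$, choose an integer $k$ with $2^k>2C$, and put $T=kL$.

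Fix $x$, and let $t_*$ maximize $\rho_t(x)$ over $[-T,T]$. Applying the defining property of $L$ a total of $k$ times gives $\rho_{t_*}(x)>2^k$. If $|t_*|\le T-L$, one more application, at the point $\phi_{t_*}(x)$, would contradict maximality. So $t_*$ is within $L$ of an endpoint, and at that endpoint $\rho\geq\rho_{t_*}(x)/C>2$. This proves \eqref{uniform}.

\step{Step 3: Constructing the transverse contact vector field}

Define a smooth function on $\Sigma$ by
$$
u=\int_{-T}^0\rho_t\,dt-\int_0^T\rho_t\,dt.
$$
Then
$$
\rho_s(x)\,u(\phi_s(x))=\int_{s-T}^s\rho_t(x)\,dt-\int_s^{s+T}\rho_t(x)\,dt.
$$
Differentiating at $s=0$ and using \eqref{derivative}, we find $cu-X(u)=\rho_T+\rho_{-T}-2>0$. By Lemma \ref{inequality}, $\Sigma$ is convex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criteria}]
(i) If $\Sigma$ is not convex, then $\rho_t(x)$ is bounded for some $x$. This point is not a zero of $X$, since at a zero $\rho_t=e^{-ct}$ with $c\neq0$. By Lemma \ref{conformal},
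$$
\beta(v)=\rho_t(x)\,\beta(d\phi_t(v))\qquad\text{for all }v\in T_x\Sigma,\ t\in\R.
$$
Letting $t\to\pm\infty$ shows that $\beta_x$ vanishes on $E^s_x$ and $E^u_x$. It also vanishes on $X(x)$. So $\beta_x=0$, a contradiction. For a Morse-Smale or Axiom A flow, the weak stable and unstable manifolds through $x$ have tangent spaces $E^s_x+\R X(x)$ and $E^u_x+\R X(x)$, so their transversality gives the hypothesis.

(ii) On a neutral closed orbit $S_t$ is periodic, so $\Sigma$ is not convex. Suppose that there is no such orbit. A zero or closed orbit carries a unique invariant probability measure. Hence, as $t\to\pm\infty$, $S_t(x)/t$ converges to the mean $c_\pm\neq0$ of $c$ over the corresponding limit set of $x$. So $S_t(x)$ is bounded below exactly when $c_-<0<c_+$.
\end{proof}

\section{Applications}\label{applications}

From now on $n\geq2$.

\subsection{Failure of $C^1$-density}

Let $Y=\R^n\times S^{n-1}$ be the unit cotangent bundle of $\R^n$, with contact form $\lambda_0=p\cdot dq$. A diffeomorphism $f$ of $\R^n$ has a \textbf{contact lift}
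$$
F(q,p)=\big(f(q),\,p'/|p'|\big),\qquad p'=p\circ(d_qf)^{-1},
$$
which satisfies $F^*\lambda_0=e^{\ell}\lambda_0$ with $\ell(q,p)=-\log|p'|$. Let $\mathcal D(\R^n)$ be the group of diffeomorphisms joined to the identity by a compactly supported isotopy.

\begin{proposition}\label{model}
There are $f\in\mathcal D(\R^n)$, with contact lift $F$, and compact sets $N_-,N_0,N_+\subset Y$, with union $N$, such that:
\begin{enumerate}[(i)]
\item $\ell<-\log2$ on $N_-$ and $\ell>\log2$ on $N_+$;
\item every continuous map $G:N\to Y$ sufficiently $C^0$-close to $F|_N$ has an orbit $(v_j)_{j\in\Z}$, $v_{j+1}=G(v_j)$, with $v_j\in N_-$ for $j<0$, $v_0\in N_0$, and $v_j\in N_+$ for $j>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Plykin's theorem \cite{Plykin}, \cite[Section 17.2]{KH}: there is a smooth embedding $g$ of a closed $2$-disc into its interior which has a hyperbolic attractor $\Lambda$ with one-dimensional stable and unstable bundles. After squaring, $g$ preserves orientation, and so extends to an element of $\mathcal D(\R^2)$. As for any hyperbolic attractor, the tangent lines to the stable manifolds form a continuous invariant line field $E^s$ on the basin of $\Lambda$.

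\step{Step 1: The set $N_+$}

At each point of the basin let $(e_1,e_2)$ be a positive orthonormal frame with $e_1\in E^s$. It is unique up to a common sign. In these frames,
$$
dg(e_1)=a\,e_1,\qquad dg(e_2)=b\,e_1+\mu\,e_2,\qquad a\mu>0.
$$
The quantities $|a|$, $|\mu|$, $b/a$ and $\mu/a$ do not depend on the signs, and are continuous. Replacing $g$ by a power, we may assume that $|a|<\frac12$ and $|\mu|>4$ on $\Lambda$. Choose a compact neighborhood $B'$ of $\Lambda$ in the basin, with $g(B')\subset\Int B'$, on which these inequalities still hold. Let $B=B'\times D^{n-2}$, where $D^{n-2}$ is the closed unit ball. By isotopy extension, some $f_0\in\mathcal D(\R^n)$ agrees with $g\times\frac12\mathrm{id}$ near $B$. Thus $f_0(B)\subset\Int B$.

For $(q,p)\in Y$ with $q\in B$ and $p(e_2)\ne0$, set
$$
w(q,p)=\left(\frac{p(e_1)}{p(e_2)},\ \frac{p_3}{|p(e_2)|},\ \dots,\ \frac{p_n}{|p(e_2)|}\right)\in\R^{n-1}.
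$$
This is independent of the sign of the frame, hence continuous. For $\kappa>0$, consider the compact set
$$
N_+=\{(q,p):q\in B,\ p(e_2)\neq 0,\ |w(q,p)|\le\kappa\}.
$$
The covector $p'=p\circ(df_0)^{-1}$ has components
$$
p'(e_1)=\frac{p(e_1)}a,\qquad p'(e_2)=\frac{p(e_2)}{\mu}\Big(1-\frac ba\,w_1\Big),\qquad p_i'=2p_i\quad(i\geq3).
$$
Take $\kappa$ so small that $|bw_1/a|\le\frac12$ on $N_+$. Then on $N_+$ the lift $F_0$ of $f_0$ satisfies
\begin{equation}\label{expand}
w\circ F_0=A\,w,\qquad A=\Big(1-\frac ba\,w_1\Big)^{-1}\mathrm{diag}\Big(\frac\mu a,\,2|\mu|,\dots,2|\mu|\Big),
\end{equation}
and the diagonal entries of $A$ exceed $2$. Where $w=0$ we have $|p'|=1/|\mu|<\frac14$. After decreasing $\kappa$, we therefore have $|p'|<\frac12$ on $N_+$.

\step{Step 2: The sets $N_-$ and $N_0$, and the map $f$}

Let $\Pi$ be the open half-space on which the first coordinate exceeds its maximum over $f_0(B)$. It is disjoint from $f_0(B)$, and it meets $\Int B$ because $f_0(B)\subset\Int B$. Fix $q_*\in\Pi\cap\Int B$. Let $(x,z)\in\R^{n-1}\times\R$ be a translate of the standard coordinates, centered so far out that $\{|x|\le6,|z|\le6\}$ lies in $\Pi$ and misses both $B$ and the support of $f_0$. Fix $x_0$ with $|x_0|=3$, and put
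$$
Q_-=\{|x|\le1,\ |z|\le1\},\qquad Q_0=\{|x-x_0|\le1,\ |z|\le1\}.
$$
Let $O\in SO(n)$ take $\partial_z$ to $e_2(q_*)$. For small $\ve>0$, define
$$
h(x,z)=\begin{cases}(5x,\ z/5)&\text{near }Q_-,\\[1mm]
q_*+\ve\,O\big(x-x_0,\ \kappa z-2\kappa|x-x_0|^2\big)&\text{near }Q_0.\end{cases}
$$
We require that $h(Q_0)\subset\Pi\cap\Int B$. Then $h$ is an orientation-preserving embedding of two disjoint balls of $\Pi$ into $\Pi$. Since $n\geq 2$, the disc theorem \cite[Chapter 8]{Hirsch} extends it to an element $h\in\mathcal D(\R^n)$ supported in $\Pi$. Set $f=h\circ f_0$. Then $f=f_0$ near $B$, and $f=h$ near $Q_-\cup Q_0$. In particular, the lift $F$ satisfies \eqref{expand} and $\ell>\log2$ on $N_+$.

Let $(x,y,z)$ denote the unit covector at $(x,z)$ which is a positive multiple of $dz+y\cdot dx$. Define
$$
N_-=\{(x,z)\in Q_-,\ |y|\le1\},\qquad N_0=\{(x,z)\in Q_0,\ |y|\le1\}.
$$
On $N_-$ we have
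\begin{equation}\label{saddle}
F(x,y,z)=(5x,\ y/25,\ z/5)
\end{equation}
and $|p'|\geq5/\sqrt2>2$. This completes the proof of (i).

The map $(x',z')=(x-x_0,\kappa z-2\kappa|x-x_0|^2)$ satisfies
$$
\kappa\,(dz+y\cdot dx)=dz'+\kappa\big(y+4(x-x_0)\big)\cdot dx'.
$$
As $\ve\to0$, the frames on $h(Q_0)$ converge, up to sign, to the frame at $q_*$. Hence $w\circ F$ converges uniformly on $N_0$ to $\kappa\,O'(y+4(x-x_0))$, for a fixed orthogonal matrix $O'$. Fix $\ve$ so small that
\begin{equation}\label{tangency}
\big|w(F(x,y,z))-\kappa\,O'\big(y+4(x-x_0)\big)\big|<\kappa\quad\text{on }N_0.
\end{equation}
In particular, the map $x\mapsto w(F(x,0,0))$ on the ball $\{|x-x_0|\le1\}$ has degree $\pm1$ at $0$.

\step{Step 3: The connecting orbit persists}

We use a degree argument in the style of covering relations \cite{ZG}. Given $G$ close to $F|_N$, join $G_0=F|_N$ to $G_1=G$ by the homotopy $G_s$ along short geodesics. If $G$ is close enough to $F|_N$, then every $G_s$ has the following properties.
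\begin{enumerate}[(a)]
\item $G_s(N_-)\subset\{|y|<1,|z|<1\}$, and $G_s(N_0\cup N_+)\subset\{q\in\Int B,\ p(e_2)\neq0\}$.
\item The image of $N_-\cap\{|x|=1\}$ misses $N_-\cup N_0$. The images of $N_0\cap\{|x-x_0|=1\}$ and of $N_+\cap\{|w|=\kappa\}$ miss $N_+$.
\end{enumerate}
Indeed, these hold for $F$ by \eqref{expand}, \eqref{saddle} and \eqref{tangency}, and each says that a compact set is mapped into an open set.

Write $N_j=N_-$ for $j<0$ and $N_j=N_+$ for $j>0$, and fix $k\geq1$. For $(s,x)\in[0,1]\times\R^{n-1}$, put $v_{-k}=(x,0,0)$ and $v_{j+1}=G_s(v_j)$ for as long as this is defined. Let
$$
\mathcal K=\{(s,x):v_j\in N_j\text{ for all }|j|\le k\},\qquad
\mathcal O=\{(s,x):v_j\in\Int N_j\text{ for all }|j|\le k\}.
$$
Then $\mathcal K$ is compact, $\mathcal O$ is open in $[0,1]\times\R^{n-1}$, and $W(s,x)=w(v_k)$ is continuous on $\mathcal K$.

Every zero of $W$ lies in $\mathcal O$. To see this, note that the constraints on $y$, $z$ and $q$ in the definition of $N_j$ hold strictly, by (a) for $j>-k$ and by the choice of $v_{-k}$ for $j=-k$. The constraints on $x$ and $w$ hold strictly, by (b) for $j<k$ and because $w(v_k)=0$ for $j=k$. Thus $W^{-1}(0)$ is a compact subset of $\mathcal O$. By homotopy invariance, the Brouwer degree at $0$ of $W(s,\cdot)$ on the slice $\mathcal O_s$ is independent of $s$.

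For $s=0$ we have $v_0=(5^kx,0,0)$, and by \eqref{expand},
$$
W(0,x)=A(v_{k-1})\cdots A(v_1)\,w\big(F(5^kx,0,0)\big).
$$
The matrix in front is diagonal with positive entries. Deforming it linearly to the identity changes neither the zero set nor the degree. Moreover, if $|5^kx-x_0|\le1$ and $w(F(5^kx,0,0))=0$, then $(0,x)\in\mathcal K$ by \eqref{saddle} and \eqref{expand}, and so $x\in\mathcal O_0$. By excision, our degree equals that of $x\mapsto w(F(5^kx,0,0))$ on the whole ball $\{|5^kx-x_0|\le1\}$. By Step 2 this is $\pm1$.

It follows that $W(1,\cdot)$ has a zero. So for every $k$, the map $G$ has an orbit segment with $v_j\in N_j$ for $|j|\le k$. Since the $N_j$ are compact, a diagonal subsequence converges to the orbit required in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}(i)]
We may assume that $U$ is an open ball. We will make $F$ a return map of the characteristic flow inside $U$.

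\step{Step 1: Creating a family of closed characteristics}

Choose an embedded isotropic circle $\gamma\subset U$. Its conformal symplectic normal bundle is trivial. By the isotropic neighborhood theorem, $\gamma$ has a neighborhood in $U$ of the form
$$
P=(-\ve,\ve)_\tau\times(\R/\Z)_\theta\times\Delta,\qquad \xi=\ker(\tau\,d\theta+\lambda_{\mathrm{st}}),
$$
where $\Delta\subset\R^{2n-1}$ is a round ball about $0$ and $\gamma=\{0\}\times\R/\Z\times\{0\}$.

Take any embedded circle in $\Sigma\cap U$. As $\dim U\geq5$, an isotopy compactly supported in $U$ moves it to $\gamma$. Now $\Sigma$ and $\{\tau=0\}$ are two co-oriented hypersurfaces containing $\gamma$. Their unit normals are homotopic as sections of the normal sphere bundle of $\gamma$, because the fiber $S^{2n-1}$ is simply connected. By uniqueness of tubular neighborhoods \cite[Chapters 4 and 8]{Hirsch}, a further isotopy in $U$ makes the two hypersurfaces agree near $\gamma$. After shrinking $P$, we have $\Sigma\cap P=\{\tau=0\}$.

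\step{Step 2: Installing the return map}

Lift a compactly supported isotopy from the identity to $f$. This gives a compactly supported contact isotopy of $Y$ from the identity to $F$, which we parametrize by $\theta\in[0,1]$ and make stationary near the endpoints. Let $V\subset Y$ be a relatively compact open set containing its support, $N$, and $F(N)$.

The hodograph map $(q,p)\mapsto(p,\ q-(q\cdot p)p,\ q\cdot p)$ is a contactomorphism from $Y$ to the $1$-jet space $J^1S^{n-1}$. Fiberwise scaling moves any compact subset of $J^1S^{n-1}$ into any neighborhood of the zero section. Hence a neighborhood of $\overline V$ has a contact embedding into a standard neighborhood of a Legendrian sphere in $\Delta$. Transport the isotopy by this embedding and extend it by the identity. Let $H_\theta$ be its Hamiltonian with respect to $\lambda_{\mathrm{st}}$. Composing the embedding with a dilation multiplies $\max|H|$ by $\delta^2$, so we may assume that $|H|<\ve$.

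Replace $\Sigma\cap P$ by the graph $\{\tau=-H_\theta\}$, and call the resulting hypersurface $\Sigma_1$. It is obtained from $\Sigma$ by an isotopy compactly supported in $U$. Identify $V$ with its image in the transversal $\{\theta=0\}$ of $\Sigma_1$. Choose the contact form $\alpha$ on $M$ so that it restricts to $\lambda_0$ on $V$. By Lemma \ref{graph}, we can choose the orientation and the volume form $\Omega$ of $\Sigma_1$ so that $X=\partial_\theta+X_{H_\theta}$ near $\R/\Z\times\overline V$. The first return map to $V$ is then $\phi_1=F$. By Lemma \ref{conformal}, $S_1=\ell$ on $V$.

\step{Step 3: No $C^1$-close hypersurface is convex}

Let $\iota:\Sigma_1\to M$ be a smooth embedding which is $C^1$-close to the inclusion. Use primes for the objects defined by $\beta'=\iota^*\alpha$ and the same volume form $\Omega$. The forms $\beta'=\iota^*\alpha$ and $d\beta'=\iota^*d\alpha$ are $C^0$-close to $\beta$ and $d\beta$. By \eqref{X} and \eqref{c}, $X'$ is $C^0$-close to $X$ and $c'$ is $C^0$-close to $c$.

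Gronwall's inequality, applied with the Lipschitz constant of the fixed field $X$, shows that $\phi'_t$ is uniformly close to $\phi_t$ for $0\le t\le2$. Also $d\theta(X')$ is close to $1$ near $\R/\Z\times\overline V$. So the first return map $G:N\to V$ of $X'$ is defined, continuous, and $C^0$-close to $F|_N$, and the return time $T(v)$ is uniformly close to $1$. Consequently $S'_{T(v)}(v)$ is uniformly close to $\ell(v)$. For all $\iota$ in a $C^1$-neighborhood of the inclusion, Proposition \ref{model}(ii) thus applies to $G$, and
$$
S'_{T(v)}(v)<-\tfrac12\quad\text{for }v\in N_-,\qquad S'_{T(v)}(v)>\tfrac12\quad\text{for }v\in N_+.
$$
Let $(v_j)$ be the orbit of $G$ given by the proposition. Summing these inequalities along it, and using that $c'$ and the return times are bounded, we get $S'_t(v_0)\to+\infty$ both as $t\to+\infty$ and as $t\to-\infty$. Hence $\inf_tJ'_t(v_0)>0$, and $\iota(\Sigma_1)$ is not convex by Theorem \ref{main}.
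\end{proof}

\subsection{Density below $C^1$}

We first state the results of \cite{EP} that we need. A \textbf{standard disc} is a disc contactomorphic to a closed hemisphere of the standard contact $S^{2n-1}$. We regard it as a subset of $(\R^{2n-1},\lambda_{\mathrm{st}})$. For such a disc $D$, we view $Q=D\times[0,a]_\theta$ as the hypersurface $\{\tau=0\}$ in $(Q\times\R_\tau,\ \lambda_{\mathrm{st}}+\tau\,d\theta)$. The choice of contact form on $D$ does not matter here, since a conformal factor can be absorbed into $\tau$. This is the model for the contact germ along a flow box of a characteristic foliation \cite[Proposition 3.2]{EP}.

\begin{definition}[{\cite[Section 2.3]{EP}}]
A vector field on $Q=D\times[0,a]$ is a \textbf{$\sigma$-plug} if:
\begin{enumerate}[(P1)]
\item it equals $\partial_\theta$ along $\partial Q$;
\item it is Morse-Smale and has a Morse Lyapunov function;
\item the trajectory entering at $(p,0)$ converges to a zero whenever $\mathrm{dist}(p,\partial D)>\sigma$;
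\item any trajectory entering at $(p,0)$ either converges to a zero or exits at a point $(p',a)$ with $\mathrm{dist}(p,p')<\sigma$.
\end{enumerate}
A \textbf{$\sigma$-plug embedding} is an embedding $Q\to Q\times\R$, isotopic to the inclusion relative to a neighborhood of $\partial Q$, whose characteristic foliation is directed by a $\sigma$-plug.
\end{definition}

\begin{theorem}[Eliashberg-Pancholi, following Honda-Huang]\label{EPthm}
\leavevmode
\begin{enumerate}[(i)]
\item \cite[Proposition 4.1]{EP} For a standard disc $D$ and every sufficiently small $\sigma>0$, there is a $\sigma$-plug embedding of $D\times[0,1]$.
\item \cite[Lemmas 2.6 and 3.3]{EP} Suppose that $\Sigma$ is closed and all zeros of $X$ are nondegenerate and hyperbolic. Then there are $\sigma>0$ and finitely many disjoint flow boxes over standard discs with the following property. If $X$ is replaced by a $\sigma$-plug in each box, then every trajectory converges to a zero in both time directions. This remains true after a sufficiently $C^1$-small perturbation of the vector field away from the boxes and from neighborhoods of the zeros.
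\end{enumerate}
\end{theorem}

We also need a version of the Kupka-Smale argument. A \emph{connection} is a nonconstant trajectory which converges to a zero in both time directions. It is \emph{transverse} if the corresponding stable and unstable manifolds are transverse along it.

\begin{lemma}\label{KS}
Consider a closed hypersurface, or an embedded copy of $Q$ which is standard near $\partial Q$, whose characteristic vector field has hyperbolic zeros. Let $\mathcal U$ be an open subset whose closure contains no zeros and no boundary points. Suppose that every connection missing $\mathcal U$ is transverse. Then an arbitrarily $C^\infty$-small perturbation, fixed outside $\mathcal U$, makes every connection transverse.
\end{lemma}

\begin{proof}
In the case of $Q$, extend the vector field by $\partial_\theta$ to make it complete. Consider graphs, in a tubular neighborhood, of small functions in the $C^\infty$-closure of $C_c^\infty(\mathcal U)$. They form a Baire space. These perturbations create no zeros. They affect neither the connections missing $\mathcal U$ nor the linearized flow along them, so those connections stay transverse.

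Exhaust the stable and unstable manifolds by compact discs, obtained by flowing the local manifolds for integer times. Transversality of a given pair of discs is an open condition, and it suffices to show that it is dense. A connection meeting $\mathcal U$ crosses some small flow box in $\mathcal U$ exactly once. By Lemma \ref{graph}, variations supported in this box move its exit point, to first order, in any prescribed direction of the transversal, since a contact vector field can take any value at a given point. The intersection of the two discs is compact. So there is a finite-dimensional family of perturbations for which the two families of discs are transverse, near the parameter $0$. By the parametric transversality theorem, the discs are transverse for almost all small parameters.
\end{proof}

A plug shrunk by the dilation has width $\delta$, but thickness only $\delta^2$ in the Reeb direction. About $1/\delta$ copies are needed to block a Euclidean $\delta$-cube of the transversal. A flow box of fixed length has just enough room to give each copy a full Euclidean $\delta$-cube of its own, and we use that room to reparametrize.

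\begin{proposition}\label{lipschitz}
Let $D$ be a standard disc, $Q=D\times[0,a]$, and $\sigma>0$. There is a constant $C$ such that for every small $\delta>0$ there is a $\sigma$-plug embedding $h_\delta$ of $Q$ with
$$
|h_\delta(v)-v|\le C\delta\quad\text{and}\quad|d_vh_\delta|\le C\qquad\text{for all }v\in Q.
$$
\end{proposition}

\begin{proof}
Constants in this proof are independent of $\delta$. Write $B_H(p,s)$ for the $d_H$-ball of radius $s$ about $p$.

\step{Step 1: The model plug}

Fix a standard disc $D_*$ and $0<r_0<1$ with
$$
B_H(0,3r_0)\subset D_*\subset B_H(0,1)\cap\{|\zeta|\le1,|z|\le1\}.
$$
By comparing volumes, there is an integer $m$ such that a $d_H$-ball of radius $2\delta$ contains at most $m$ points of any $r_0\delta$-separated set. The metric $d_H$ induces the usual topology on the compact set $D_*$. So Theorem \ref{EPthm}(i) gives a plug embedding $h$ of $Q_*=D_*\times[0,1]$ with two properties: all trajectories entering through $B_H(0,2r_0)$ converge to zeros, and every trajectory which passes through is displaced by less than $r_0/(m+1)$ in the metric $d_H$. Fix this $h$, and extend it by the inclusion to $\R^{2n}=\{\tau=0\}$.

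\step{Step 2: Placing the copies}

Let $D'=\{p\in D:\mathrm{dist}(p,\partial D)\geq\sigma\}$, and let $\{p_i\}$ be a maximal $r_0\delta$-separated subset of $(D',d_H)$. The left translates
$$
T_i=p_i\cdot\{|\zeta|\le2\delta,\ |z|\le2\delta\}
$$
have Euclidean diameter $O(\delta)$, so they lie in $\Int D$ for small $\delta$.

Fix $i$. The balls $B_H(p_j,r_0\delta/2)$ for which $T_j$ meets $T_i$ are disjoint, each has volume proportional to $\delta^{2n}$, and all lie in a Euclidean ball of volume $O(\delta^{2n-1})$. So there are at most $C_1/\delta$ of them, for some constant $C_1$. We can therefore color the indices with $K=\lceil C_1/\delta\rceil+1$ colors so that sets $T_i$ of the same color are disjoint. Put $\eta=a/(3K)$, which is comparable to $\delta$. If $i$ has color $k\in\{1,\dots,K\}$, put $\theta_i=(3k-2)\eta$. The boxes
$$
\widehat T_i=T_i\times[\theta_i-\eta,\ \theta_i+2\eta]\subset Q
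$$
have disjoint interiors.

Let $L_i$ be left translation by $p_i$ in $(\zeta,z)$, combined with translation by $\theta_i$ in $\theta$. Let
$$
\Phi(\zeta,z,\theta,\tau)=(\delta\zeta,\ \delta^2z,\ \eta\theta,\ \delta^2\tau/\eta).
$$
Both maps preserve $\ker(\lambda_{\mathrm{st}}+\tau\,d\theta)$. For each $i$, replace $L_i\Phi(Q_*)\subset\widehat T_i$ by the small plug $L_i\Phi(h(Q_*))$. Call the resulting hypersurface $Q_\delta$.

\step{Step 3: A uniformly Lipschitz parametrization}

Factor $\Phi=E\circ\Psi$, where $\Psi$ multiplies $z$ by $\delta$ and fixes the other coordinates, and
$$
E(\zeta,z,\theta,\tau)=(\delta\zeta,\ \delta z,\ \eta\theta,\ \delta^2\tau/\eta).
$$
Since $\eta$ is comparable to $\delta$, we have $\|E\|=O(\delta)$ and $\|E^{-1}\|=O(\delta^{-1})$.

Choose a cutoff function $\chi(\zeta,\theta)\in[0,1]$ which equals $1$ on $\{|\zeta|\le1,\ 0\le\theta\le1\}$ and has compact support in $\{|\zeta|<2,\ -1<\theta<2\}$. Choose $\psi\in C_c^\infty((-2,2))$ with $\psi(z)=z$ on $[-1,1]$ and $\psi'\le1$. Define
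$$
\widetilde\Psi(\zeta,z,\theta,\tau)=\big(\zeta,\ z-(1-\delta)\chi(\zeta,\theta)\psi(z),\ \theta,\ \tau\big).
$$
The $z$-derivative of the second entry is at least $\delta$, so $\widetilde\Psi$ is a diffeomorphism. It preserves $\{\tau=0\}$, it agrees with $\Psi$ on $Q_*\times\R$, and its derivative is bounded independently of $\delta$. Hence
$$
\widetilde\Psi(h(\R^{2n}))=\big(\R^{2n}\setminus\Psi(Q_*)\big)\cup\Psi(h(Q_*)).
$$
Now define
$$
h_\delta=L_i\circ E\circ\widetilde\Psi\circ h\circ E^{-1}\circ L_i^{-1}\quad\text{on }\widehat T_i,
$$
and let $h_\delta$ be the inclusion elsewhere. The formula gives the inclusion near $\partial\widehat T_i$, so $h_\delta$ is a smooth embedding with image $Q_\delta$. It is isotopic to the inclusion relative to a neighborhood of $\partial Q$, using the isotopy of $h$ and the linear isotopy from $\widetilde\Psi$ to the identity. The maps $L_i^{\pm1}$ have uniformly bounded derivatives, and $h$ is fixed. So $|dh_\delta|=O(1)$, and $h_\delta$ moves points by $O(\delta)$.

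\step{Step 4: The plug conditions}

Outside the small plugs, the characteristic foliation of $Q_\delta$ is directed by $\partial_\theta$. This gives (P1). It also shows that the small plugs met by a trajectory have strictly increasing colors.

Consider the trajectory entering at $(p,0)$. Each passage through a small plug changes its position in $D$ by less than $r_0\delta/(m+1)$ in the metric $d_H$. If it met $m+1$ small plugs, the centers of the first $m+1$ would all lie in $B_H(p,2\delta)$, which is impossible. So it meets at most $m$ of them, and outside them its position stays within $mr_0\delta/(m+1)$ of $p$. In each small plug it either converges to a zero or exits at the top. This gives (P4) for small $\delta$.

If $p\in D'$, then $d_H(p,p_i)\le r_0\delta$ for some $i$, by maximality. Unless it is trapped earlier, the trajectory reaches the level $\theta=\theta_i$ within $(2-\frac1{m+1})r_0\delta$ of $p_i$. It is then trapped by the $i$th small plug. This gives (P3).

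These estimates leave a margin, so they survive a sufficiently small perturbation outside the small plugs. Connections inside one small plug are transverse. By Lemma \ref{KS}, such a perturbation, fixed near $\partial Q$, makes all connections transverse. We take it small enough to preserve the bounds of Step 3. Every trajectory begins and ends at a zero or on $\partial Q$. Order the zeros first by color, and then within each small plug by its Lyapunov function. Every connection increases this order. By \cite[Lemma 2.3]{EP}, these two properties imply that there is a Lyapunov function, and it is Morse because the zeros are nondegenerate. This gives (P2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}(ii)]
After a $C^\infty$-small perturbation of $\Sigma$, the zeros of $X$ are nondegenerate and hyperbolic \cite[Section 3.1]{EP}. Let $\iota$ be the inclusion of this perturbed hypersurface. Fix $\sigma$ and flow boxes as in Theorem \ref{EPthm}(ii), together with a model neighborhood of each box. For small $\delta$, the embeddings of Proposition \ref{lipschitz} fit into these neighborhoods. Installing them gives an embedding $\iota_\delta$, isotopic to $\iota$, for which every characteristic converges to a zero in both time directions.

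Apply Lemma \ref{KS}, taking $\mathcal U$ to be the complement of the boxes and of small closed neighborhoods of the original zeros. A connection missing $\mathcal U$ lies in one box, so it is transverse by (P2). By the last assertion of Theorem \ref{EPthm}(ii), an arbitrarily small perturbation of $\iota_\delta$ therefore has a Morse-Smale characteristic foliation without closed orbits. It is convex by Corollary \ref{criteria}, and we again call it $\iota_\delta$.

View $M$ inside a Euclidean space and put $e_\delta=\iota_\delta-\iota$. Then $|e_\delta|\le C\delta$ and $|de_\delta|\le C$, with $C$ independent of $\delta$. For all $x,x'\in\Sigma$,
$$
|e_\delta(x)-e_\delta(x')|\le\min\{2C\delta,\ C\,\mathrm{dist}(x,x')\}\le2C\,\delta^{1-r}\,\mathrm{dist}(x,x')^r.
$$
Since $r<1$, it follows that $\iota_\delta\to\iota$ in the $C^r$-topology as $\delta\to0$.
\end{proof}

The last assertion of Theorem \ref{threshold} follows from (i) and (ii), because for $r\geq1$ the $C^r$-topology is at least as fine as the $C^1$-topology.

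\end{document}
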